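\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem*{ques}{Question}
\newtheorem*{rem}{Remark}
\newtheorem*{convent}{Conventions}

\newcommand{\bz}{\mathbb{Z}}
\newcommand{\bff}{\mathbb{F}}
\newcommand{\bl}{\mathbb{L}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\cu}{\mathcal{U}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\eps}{\epsilon}
\newcommand{\Map}{\operatorname{Map}}

\begin{document}

\title{The integral invariance of configuration spaces of topological manifolds modulo Kervaire classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f:N\to M$ be a simple homotopy equivalence of closed oriented topological manifolds of dimension at least five. Suppose that $\pi_1(M)$ has odd order and that the Kervaire classes of $f$ vanish. We prove that for every $k$ the spaces of $k$ distinct points in $N$ and in $M$ are equivariantly homotopy equivalent. No prime is inverted and no smooth structure is assumed. The same conclusion holds for any finite fundamental group if $f$ is divisible by $8$ in the structure group of $M$. For an infinite fundamental group and such an $f$, it holds for finite covers after completion at any prime, including $2$.
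\end{abstract}

\section*{Introduction}

Let $F(M,k)$ be the space of ordered $k$-tuples of distinct points in a closed manifold $M$. Cohen, Klein and Sullivan \cite{CKS} deduced the homotopy invariance of the string topology loop product from that of a stabilized form of $F(M,2)$. They asked whether the spaces $F(M,k)$ themselves are homotopy invariants of simply connected manifolds. Some hypothesis is needed, because Longoni and Salvatore \cite{LS} distinguished the configuration spaces of the lens spaces $L(7,1)$ and $L(7,2)$. Those two manifolds are homotopy equivalent but not simple homotopy equivalent. This suggests a wider question, recorded for $k=2$ in \cite{RS}.

\begin{ques}
{\sl Do simple homotopy equivalent closed manifolds have homotopy equivalent configuration spaces?}
\end{ques}

In dimensions $n\ge5$ the simple homotopy equivalences $f:N\to M$, taken up to homeomorphism of $N$, form an abelian group $\cs(M)$, the topological structure group \cite{Ra92}. This group is often infinite, since it records Pontrjagin classes and $\rho$-invariants. Our goal is to show that configuration spaces do not depend on its infinite part, even integrally.

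Write $\bl(R)$ for the quadratic $L$-theory spectrum of a ring $R$. The normal invariant $\eta(f)$ lies in $H_n(M;\bl(\bz))$. We call its image
$$
\kappa(f)\in H_n(M;\bl(\bff_2))
$$
the \emph{total Kervaire class} of $f$. By Lemma \ref{coeff} below, it lies in a subgroup isomorphic to $(\bz/2)^{b(M)}$, where
$$
b(M)=\sum_{\substack{0<j<n\\ j\equiv n+2 \ (\mathrm{mod}\ 4)}}\dim H_j(M;\bff_2).
$$
If $G$ is a finite quotient of $\pi_1(M)$, let $F_G(M,k)$ be the corresponding $G^k$-cover of $F(M,k)$. The wreath product $G\wr\Sigma_k$ acts freely on it.

\begin{theorem}\label{main}
Let $f:N\to M$ be a simple homotopy equivalence of closed, connected, oriented topological manifolds of dimension $n\ge5$, and let $\pi=\pi_1(M)$. Assume one of the following.
\begin{itemize}
\item[\rm(a)] The group $\pi$ is finite of odd order, and $\kappa(f)=0$.
\item[\rm(b)] The group $\pi$ is arbitrary, and the class of $f$ lies in $8\,\cs(M)$.
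\end{itemize}
Then the following hold for every $k$.
\begin{enumerate}
\item If $\pi$ is finite, $F(N,k)$ and $F(M,k)$ are $\Sigma_k$-equivariantly homotopy equivalent.
\item For every finite quotient $G$ of $\pi$ and every prime $p$, the $p$-profinite completions of $F_G(N,k)$ and $F_G(M,k)$ are $G\wr\Sigma_k$-equivariantly equivalent.
\end{enumerate}
\end{theorem}

Say that two manifolds have the same \emph{configuration type} if conclusion (1) holds for all $k$. They then also have homotopy equivalent unordered configuration spaces.

\begin{corollary}\label{count}
Let $M$ be as above, with $\pi$ finite. The manifolds simple homotopy equivalent to $M$ fall into finitely many configuration types. If $\pi$ has odd order there are at most $2^{b(M)}$ types. In particular there is only one if $b(M)=0$.
\end{corollary}

For example, every topological manifold homotopy equivalent to $\mathbb{HP}^m$, $m\ge2$, has the configuration spaces of $\mathbb{HP}^m$. A fake lens space of odd order and dimension at least five has $b=0$, so its configuration type is determined by its simple homotopy type. For a general simply connected topological manifold, the question of \cite{CKS} is reduced to finitely many cases, indexed by Kervaire classes.

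\medskip
Earlier integral results restrict the number of points or pass to a stable range. Levitt \cite{Levitt} treated two points in $2$-connected manifolds. Aouina and Klein \cite{AK} proved invariance after repeated suspension. Idrissi \cite{Id26} has recently treated $k\le c$ points in $c$-connected smooth manifolds, and Postnikov truncations for all $k$. His introduction also describes Schultz's theorem on two points in simply connected smooth manifolds, and Raptis's theorem that cell-like maps of manifolds preserve configuration spaces. For all $k$, the real homotopy type is an invariant of simply connected smooth manifolds, by Campos and Willwacher \cite{CW} and by Idrissi \cite{Id19}.

Our argument changes the map $f$ within its homotopy class. We arrange that it is an equivalence in mod $p$ homology not only globally, but over every open set, up to an arbitrarily small displacement. Such maps suffice to compare $p$-completed configuration spaces. They exist for two reasons. First, signatures disappear modulo $p^r$. For instance, the sum of eight squares has a Lagrangian modulo every integer. Second, a matrix entry that joins distant points and is divisible by a high power of $p$ can be traded for a chain of short entries, each divisible by $p$.

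The trading is a $p$-adic form of Higman's linearization trick \cite{Higman}, and the surgery is a controlled relative of the homology surgery of Cappell and Shaneson \cite{CS}. Two earlier results suggested the strategy. Dranishnikov, Ferry and Weinberger \cite{DFW} realized odd torsion in $\cs(M)$ by cell-like maps to a common infinite-dimensional space. Krannich and Kupers \cite{KK} used finite quotients of mapping class groups to show that framed configuration spaces do not detect the Milnor sphere. Neither result is used in the proof.

Section 1 states the theorem on the existence of these maps and derives Theorem \ref{main} from it. Section 2 proves it.

\begin{rem}
We do not settle the Question in full. In particular we do not decide whether configuration spaces can detect a nonzero $\kappa(f)$ when $M$ is simply connected. For infinite $\pi$ we obtain only the completed statement (2).
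\end{rem}

\begin{convent}
Manifolds are topological, and $M$ carries a fixed metric. The $\eps$-neighborhood of a set $U$ is $U^\eps$. Equivariant statements are understood in the Borel sense. A space is \emph{$p$-finite} if it has finitely many components and finitely many nonzero homotopy groups, all of them finite $p$-groups. A \emph{$p$-profinite space} is a functor from $p$-finite spaces to spaces that preserves finite homotopy limits. The completion of $X$ is $T\mapsto\Map(X,T)$. A map of $p$-profinite spaces is an equivalence if it is an isomorphism on $\bff_p$-cohomology. For simply connected spaces of finite type this completion is the usual $p$-completion. See \cite{Lurie}.
\end{convent}

\section{A theorem about acyclic maps}

For a map $g:N\to M$ and an open set $U\subset M$, let $K^*(U)$ be the $\bff_p$-cohomology of the algebraic mapping cone of $g^{-1}(U)\to U$.

\begin{definition}
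The map $g$ is \emph{$\eps$-acyclic mod $p$} if the restriction $K^*(U^\eps)\to K^*(U)$ is zero for every open set $U\subset M$.
\end{definition}

\begin{theorem}\label{acyclic}
Let $f$ be as in Theorem \ref{main}. For every prime $p$ and every $\eps>0$, $f$ is homotopic to a map that is $\eps$-acyclic mod $p$.
\end{theorem}

We assume Theorem \ref{acyclic} for the remainder of this section. Fix $p$, $k$ and $G$, and put $\Gamma=G\wr\Sigma_k$. Choose maps $g_i\simeq f$ that are $\eps_i$-acyclic mod $p$, with $\eps_i\to0$. Let $\bar M$ and $\bar N$ be the $G$-covers, and let $h_i:\bar N^k\to\bar M^k$ be induced by $g_i$. Let $\Delta_M\subset\bar M^k$ consist of the tuples in which two coordinates have the same image in $M$, and define $\Delta_N$ likewise. Put
$$
X=F_G(N,k)=\bar N^k-\Delta_N,\qquad Y=F_G(M,k)=\bar M^k-\Delta_M .
$$
The set $\Delta_M$ is a finite union of submanifolds whose nonempty intersections are powers of $\bar M$. It is therefore a compact ANR, and $f$ induces a homotopy equivalence $\Delta_N\to\Delta_M$. Duality now gives a $\Gamma$-equivariant equivalence of integral chain complexes
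$$
\theta:\ C_*(X)\simeq C^{nk-*}(\bar N^k,\Delta_N)\simeq C^{nk-*}(\bar M^k,\Delta_M)\simeq C_*(Y).
$$
It depends only on the homotopy class of $f$. These complexes have finitely generated homology. Since $\Gamma$ acts freely on the manifolds $X$ and $Y$, they are perfect over $\bz[\Gamma]$.

Write $K_i^*$ for the cohomology of the cone of $h_i$ over open subsets of $\bar M^k$.

\begin{lemma}\label{product}
If the closure of the open set $O'$ lies in the open set $O\subset\bar M^k$, then $K^*_i(O)\to K_i^*(O')$ is zero for all large $i$.
\end{lemma}

\begin{proof}
Call a product $U_1\times\dots\times U_k$ of small open sets a box. Apply $g_i$ one coordinate at a time. This filters the cone over a box by $k$ pieces, each a tensor product with one factor equal to the cone over some $U_a$. Enlarging the box by $\eps_i$ induces zero on each piece. Hence enlarging it by $k\eps_i$ induces zero on $K_i^*$.

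Now cover $O'$ by small boxes. Their intersections are boxes, so enlarging all of them by $k\eps_i$ induces zero on the $E_1$-term of the Mayer--Vietoris spectral sequence. The groups $K^*_i$ vanish above degree $nk+1$. Thus $nk+2$ successive enlargements induce zero on $K_i^*$. For large $i$ all the enlarged boxes lie in $O$.
\end{proof}

\begin{proposition}\label{padic}
There is a $\Gamma$-equivariant equivalence $\phi_p$ from the $p$-profinite completion of $X$ to that of $Y$. It induces $\theta$ on chains with coefficients in $\bz/p^s$, for every $s$.
\end{proposition}

\begin{proof}
Let $D_j$ be the closed $1/j$-neighborhood of $\Delta_M$ in an invariant metric. Put
$$
O_j=\bar M^k-D_j,\qquad D_{ij}=h_i^{-1}(D_j),\qquad P_{ij}=h_i^{-1}(O_j).
$$
Points with distinct images are distinct, so we have equivariant maps
$$
X\supset P_{ij}\xrightarrow{\ h_i\ }O_j\subset Y .
$$
Choose a nonprincipal ultrafilter $\cu$ on the set of indices $i$. For a $p$-finite space $T$ set
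$$
P(T)=\operatorname*{holim}_j\ \prod_{\cu}\Map(P_{ij},T),
$$
where $\prod_\cu$ is the ultraproduct. Ultraproducts commute with finite homotopy limits, so $P$ is a $p$-profinite space with an action of $\Gamma$. It maps to the completions of $X$ and of $Y$. We show that both maps are equivalences.

Consider systems of groups indexed by $i$ and $j$, with transition maps in $j$. Call such a system \emph{null} if for every $j$ there is a $j'>j$ such that the transition map between $j$ and $j'$ is zero for all large $i$. In a long exact sequence of systems, if two out of every three are null then so is the third. A null tower has vanishing $\lim$ and $\lim^1$ after taking ultraproducts. Also $H^*(X;\bff_p)$ and $H^*(Y;\bff_p)$ are finite, hence equal to their ultrapowers. So it suffices to show that
$$
H^*(Y,O_j),\qquad H^*(O_j,P_{ij}),\qquad H^*(X,P_{ij})
$$
are null. Here the coefficients are $\bff_p$, and relative groups refer to mapping cones.

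By Alexander duality, the first is dual to $\check H^{nk-*}(D_j,\Delta_M)$. This is null because $\Delta_M$ is an ANR. The second is null by Lemma \ref{product}. The third is dual to $\check H^{nk-*}(D_{ij},\Delta_N)$, and for it we use the exact sequence of the triple
$$
\Delta_N\longrightarrow D_{ij}\longrightarrow D_j .
$$
The system $\check H^*(D_j,D_{ij})$ is null by Lemma \ref{product}, applied to open sets lying between $D_{j+1}$ and $D_j$. The system $\check H^*(D_j,\Delta_N)$ is isomorphic to $\check H^*(D_j,\Delta_M)$, so it is null too. Hence the third system is null. This defines $\phi_p$.

It remains to identify the map on chains. The map $h_i:P_{ij}\to O_j$ is proper of degree one. So it has an equivariant Umkehr map $h_i^!:C_*(O_j)\to C_*(P_{ij})$ with $h_{i*}h_i^!\simeq1$. Under duality, $h_i^!$ is the pullback from $(\bar M^k,D_j)$ to $(\bar N^k,D_{ij})$. Its composite with the inclusion into $C_*(X)$ is therefore $\theta^{-1}\iota_j$, where $\iota_j:C_*(O_j)\to C_*(Y)$ is the inclusion. It follows that $\phi_p\theta^{-1}\iota_j\simeq\iota_j$ modulo $p^s$. Finally, $C_*(Y)$ is perfect and is the colimit of the $C_*(O_j)$. So $\iota_j$ has a homotopy section for large $j$, and $\phi_p\simeq\theta$ modulo $p^s$.
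\end{proof}

To assemble the primes we use a Hasse principle of the kind due to Sullivan \cite{Sullivan} and Wilkerson \cite{Wilkerson}. We include a proof of the equivariant form we need.

\begin{lemma}\label{hasse}
Let a finite group $\Gamma$ act freely on simply connected manifolds $X$ and $Y$ with finitely generated homology. Let $\theta:C_*(X)\to C_*(Y)$ be an equivariant chain equivalence. Suppose that for every $p$ there is an equivariant equivalence $X^\wedge_p\to Y^\wedge_p$ inducing the $p$-completion of $\theta$. Then $X$ and $Y$ are equivariantly homotopy equivalent.
\end{lemma}

\begin{proof}
We first record a fact about orbits. Let a finitely generated nilpotent group $U$ act on a finitely generated abelian group $B$ by affine maps, with nilpotent linear part. Two elements of $B$ that lie in one $U^\wedge_p$-orbit in $B\otimes\bz_p$, for every $p$, lie in one $U$-orbit. Moreover, stabilizers commute with $p$-completion. If the linear part is trivial, the action is given by a homomorphism $U\to B$. The two assertions then follow from the exactness of completion, and from the fact that a finitely generated abelian group embeds in the product of its completions. In general, induct on an invariant filtration of $B$ with trivial action on the quotients, replacing $U$ by a stabilizer at each step.

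Put $C=C_*(Y)$. Let $\cm_j$ be the space of pairs $(T,c)$ of the following kind. The space $T$ is a simply connected $\Gamma$-space of finite type with no homotopy above degree $j$. The map $c:C\to C_*(T)$ is equivariant, $(j+1)$-connected, and preserves the augmentation. Define $\cm_j(p)$ in the same way, with $p$-complete spaces and completed chains. The Postnikov sections of $Y$, and those of $X$ together with $\theta^{-1}$, give two points of $\cm_j$. By hypothesis they lie in one component of each $\cm_j(p)$.

The space $\cm_1$ is contractible. We describe the fiber of the truncation map $\cm_{j+1}\to\cm_j$ over $(T,c)$. Let $A=H_{j+2}(\operatorname{cone}c)$, the lowest homology group of the cone. The canonical map $C_*(T)\to A[j+2]$ is a $k$-invariant and defines a fibration $T^+\to T$ with fiber $K(A,j+1)$. Let $\Phi$ be the fiber of $C_*(T)\to A[j+2]$. Both $C$ and $C_*(T^+)$ map canonically to $\Phi$.

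If $(T',c')$ lies over $(T,c)$, the relative Hurewicz theorem identifies $\pi_{j+1}(T')$ with $A$, and the $k$-invariant of $T'$ with the one above. Hence the fiber is a union of components of the space of lifts of $C\to\Phi$ to $C_*(T^+)$. When nonempty, this space of lifts is a torsor under
$$
\Map_{\bz[\Gamma]}\bigl(C,\ \operatorname{fiber}(C_*(T^+)\to\Phi)\bigr).
$$
Since $C$ is perfect, the homotopy groups of this mapping space are finitely generated. Their $p$-completions are the corresponding groups for $\cm_{j+1}(p)$.

The group $\pi_1(\cm_j)$ acts trivially on $H_i(T)$ for $i\le j$. So it acts nilpotently on $\pi_*(T)$ \cite{Dror}. It then acts nilpotently on $H_*(T)$, on $A$, on $H_*(T^+)$, and on the homotopy groups just described. Induction on $j$, using the homotopy exact sequence and the fact about orbits, now shows three things. The homotopy groups of $\cm_j$ are finitely generated and nilpotent. Their completions are the homotopy groups of $\cm_j(p)$. And $\pi_0\cm_j\to\prod_p\pi_0\cm_j(p)$ is injective.

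Thus the $j$-th Postnikov sections of $X$ and $Y$ are equivariantly equivalent for every $j$. For $j$ larger than both dimensions, obstruction theory lifts such an equivalence to an equivariant map $X\to Y$. This map is a homology isomorphism, hence an equivariant homotopy equivalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Statement (2) is Proposition \ref{padic}. If $\pi$ is finite, take $G=\pi$. Then $X$ and $Y$ are simply connected by general position. Since $C_*(X)$ is perfect, a map that agrees with $\theta$ modulo every $p^s$ agrees with it after $p$-completion. So Lemma \ref{hasse} gives a $\Gamma$-equivariant equivalence $X\simeq Y$. Dividing by $\pi^k$ proves (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{count}]
Let $f_1:N_1\to M$ and $f_2:N_2\to M$ be simple homotopy equivalences. By Ranicki's composition formula \cite{Ra09}, the isomorphism $f_{2*}:\cs(N_2)\to\cs(M)$ takes $[f_2^{-1}f_1]$ to $[f_1]-[f_2]$. The same holds for normal invariants. So the configuration type of $N$ depends only on the class of $f$ in $\cs(M)/8\,\cs(M)$. This group is finite when $\pi$ is finite. When $\pi$ has odd order, the type depends only on $\kappa(f)$.
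\end{proof}

\section{Short surgery and the proof of Theorem \ref{acyclic}}

\subsection{Short complexes and surgery data}

Choose a compact polyhedron $V$ that is a disk bundle over $M$, such as a normal disk bundle in a Euclidean space of high dimension \cite{KS}. Fix $\eps>0$, and triangulate $V$ so that each simplex has image of diameter less than $\eps$ in $M$.

Our modules are finitely generated free modules over $\bz[\pi]$ or $(\bz/p^r)[\pi]$. Each has a $\pi$-invariant basis over the coefficient ring, whose elements are located equivariantly at vertices of the universal cover $\tilde V$. A homomorphism has \emph{radius} at most $l$ if each nonzero matrix entry joins vertices at most $l$ edges apart.

A homomorphism is \emph{short} if each nonzero entry joins vertices that are connected by a path with small image in $M$. Here ``small'' means of diameter at most a bound that depends only on $M$ and $\eps$, and tends to zero with $\eps$. We enlarge this bound a number of times that depends only on $n$. Sums of short homomorphisms are short, with no change in the bound.

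We use the following standard facts.

\begin{itemize}
\item[(F1)] A degree one normal map $g:W\to M$ has a kernel $K(g)$. This is an $n$-dimensional quadratic Poincar\'e complex of $(\bz,V)$-modules in Ranicki's sense, and normal cobordisms give algebraic cobordisms. Over a ring $R$, the cobordism group of such complexes is $H_n(M;\bl(R))$, and $K(f)$ represents $\eta(f)$. The assignment $f\mapsto K(f)$ is a homomorphism from $\cs(M)$ to the cobordism group formed using only complexes and cobordisms that are simple contractible over $\bz[\pi]$. See \cite[\S\S13--18]{Ra92}. We use the connective theory, so that everything lies in degrees $0,\dots,n+1$.

\item[(F2)] These complexes and cobordisms are short, and their duality maps are short chain equivalences \cite[\S5]{PQR}. The duality maps are triangular with respect to the simplices of $V$. So their torsions lie in the subgroup of $K_1(R[\pi])$ generated by $K_1(R)$ and $\pi$.

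\item[(F3)] Normal maps, quadratic Poincar\'e complexes and cobordisms can be made highly connected by surgery below the middle dimension, preserving shortness \cite[\S4]{PQR}, \cite{RY}. On chain complexes this takes a number of matrix operations that is bounded in terms of $n$, and it preserves torsions.

\item[(F4)] If $2j+3\le n$, a $(j+1)$-connected map from a closed $n$-manifold to a compact polyhedron is homotopic to one that is $(j+1)$-connected over every open set. This is the theorem of Bestvina and Walsh; see \cite{BFM}.
\end{itemize}

Apply (F4) to $N\to V$, and project to $M$. If $n=2q+1$, this makes $f$ $q$-connected over every open set. We then put $W=N$ and $g=f$. If $n=2q$, it makes $f$ $(q-1)$-connected over every open set. Surgery on small $(q-1)$-spheres then gives a normal map $g:W\to M$ that is $q$-connected with short control. Here $W$ is the connected sum of $N$ with copies of $S^q\times S^q$.

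We write quadratic forms as sums of monomials $x\cdot y$ in the coordinates, taken modulo the action of $\pi$ and the relation $x\cdot y=\pm y\cdot x$. The forms on a given module make up a direct sum of copies of $\bz$ and $\bz/2$. The hyperbolic plane is $u\cdot v$. Following \cite{Ra80}, we describe the remaining surgeries by algebraic data.

\medskip
\emph{Even dimensions, $n=2q$.} The kernel $K(g)$ is a short nonsingular $(-1)^q$-quadratic form $(K,\psi)$. We allow ourselves to add hyperbolic planes to it, by trivial surgeries. A \emph{datum} is a homomorphism $\alpha:\Lambda\to K$ with $\alpha^*\psi\alpha=0$. Its \emph{result} is the complex
$$
\Lambda\to K\to\Lambda^*.
$$

\emph{Odd dimensions, $n=2q+1$.} The kernel is a short complex $K_{q+1}\to K_q$ whose differential is a simple isomorphism over $\bz[\pi]$. A \emph{datum} is a homomorphism $\alpha:\Lambda\to K_q$ together with a $(-1)^{q+1}$-quadratic form $\delta$ on $\Lambda$. Its \emph{result} is the complex
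$$
K_{q+1}\oplus\Lambda\to K_q\oplus\Lambda^*
$$
obtained by algebraic surgery. The off-diagonal blocks are given by $\alpha$ and its adjoint, and the lower right block is the symmetrization of $\delta$. Cancelling $K_{q+1}$ against $K_q$ over $\bz[\pi]$ turns $\delta$ into the \emph{Wall form}
$$
w=\delta-\alpha^*s\alpha ,
$$
where $s$ is a form on $K_q$ that depends only on $K(g)$.

\medskip
In both cases a datum is a highly connected cobordism from $K(g)$ to its result. By (F3), a null-cobordism of $K(g)$ can be turned into a datum with contractible result.

\begin{definition}
A datum is \emph{admissible} if its result is simple contractible over $\bz[\pi]$, and its union with the trace of the surgeries from $f$ to $g$ is zero in $L^s_{n+1}(\bz[\pi])$.
\end{definition}

In odd dimensions this says that $w$ is simple, nonsingular and stably hyperbolic. In even dimensions the standard Lagrangian of the summands $S^q\times S^q$ is admissible. So is its image under any product of elementary unitary transformations and flips.

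\begin{lemma}\label{realize}
Suppose there is a short admissible datum whose result has a short contraction mod $p$. Then $f$ is homotopic to a map that is $\eps'$-acyclic mod $p$, where $\eps'\to0$ as $\eps\to0$.
\end{lemma}

\begin{proof}
We carry out middle-dimensional surgery with control, as in \cite[\S4]{PQR}. Each basis element of $\Lambda$ maps to a cycle lying over a small ball. By the local Hurewicz theorem, this cycle is represented by a framed immersed $q$-sphere with a small null-homotopy in $M$.

If $n=2q$, the intersection and self-intersection numbers vanish. The map $g$ is locally $1$-connected and $q\ge3$, so there are small Whitney disks, and the spheres can be made disjoint and embedded. If $n=2q+1$, general position embeds them. The embedded link determines a short form on $\Lambda$, and a finger move along a short arc changes that form by the corresponding monomial \cite[Theorem 5.8]{Wall}. So we may arrange that the form is $\delta$.

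Surgery on these spheres gives $g':N'\to M$. Its kernel is short equivalent to the result of the datum \cite[II, \S7]{Ra80}. A short contraction mod $p$ makes every mod $p$ cycle over $U$ bound over a small neighborhood of $U$. Hence $g'$ is $\eps'$-acyclic.

By admissibility, $g'$ is a simple homotopy equivalence, and it is joined to $f$ by a normal cobordism with vanishing surgery obstruction. Surgery and the $s$-cobordism theorem give a homeomorphism $N\to N'$ whose composite with $g'$ is homotopic to $f$.
\end{proof}

\subsection{Shortening a datum}

The data that we can construct are short only modulo a power of $p$.

\begin{definition}
A datum is \emph{$(r,l)$-good} if it is admissible, its result has a short contraction mod $p$, and each of its matrices has the form
\begin{equation}\label{almost}
(\text{short})+p^r\cdot(\text{radius at most } l).
\end{equation}
\end{definition}

\begin{proposition}\label{shorten}
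Given $\eps$, $g$ and $l$, there is an $r$ with the following property. If there is an $(r,l)$-good datum, then there is a short admissible datum whose result has a short contraction mod $p$.
\end{proposition}

It is essential that $r$ does not depend on the rank of $\Lambda$.

\begin{proof}[Proof for odd $n$]
Replace $\alpha$ by its short part, and alter $\delta$ so that the Wall form does not change. This alters $\delta$ by $p^r$ times a form whose radius is bounded in terms of $l$ and $g$. Enlarge $l$ accordingly, and take $r>l$. Now $\alpha$ is short, and $\delta$ is a short form plus monomials $c\,x\cdot y$ of radius at most $l$, with $p^r\mid c$.

Take such a monomial and a shortest edge path from $x$ to $y$. Add to $\Lambda$ a hyperbolic plane $u\cdot v$, located at the next vertex of the path after $x$, and extend $\alpha$ by zero. Make the elementary substitution $u\mapsto u-px$, $v\mapsto v+(c/p)y$. It does not affect $\alpha$, and
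$$
c\,x\cdot y+(u-px)\cdot\bigl(v+(c/p)y\bigr)=u\cdot v-p\,x\cdot v+(c/p)\,u\cdot y .
$$
The only long monomial on the right is one edge shorter than before. Repeat until all monomials are short. Since $r>l$, every new monomial other than the terms $u\cdot v$ is divisible by $p$.

The Wall form has been stabilized and subjected to elementary substitutions, so the new datum is admissible. Modulo $p$ it is the old datum plus hyperbolic planes. Hence its result has a short contraction mod $p$.
\end{proof}

In even dimensions the equation $\alpha^*\psi\alpha=0$ has to be preserved, and this takes more work.

\begin{proof}[Proof for even $n$]
A \emph{path} will be an edge path in $\tilde V$ in which constant steps are allowed. A \emph{move} changes one interior vertex of a path. Let $l_1$ be $2l$ plus the number of edges needed to cross any of the short distances that occur below. The complex $\tilde V$ is simply connected and $V$ is finite. So there is an $e\ge l_1$ with the following property: two paths of length $e$ with the same endpoints, each having at most $l_1$ nonconstant steps, are related by a sequence of moves. Take $r=l+e+1$.

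\smallskip
\emph{Step 1: new variables.} Let $u$ be a coordinate of $\Lambda$. For each path $\gamma$ of length $1\le|\gamma|\le e$ starting at the location of $u$, introduce a variable $u_\gamma$ located at the end of $\gamma$. For the path of length zero put $u_\gamma=u$. The new variables are the coordinates of a module $E$. Define a short homomorphism $d:\Lambda\oplus E\to E$ with coordinates
$$
d_{u,\gamma}=u_\gamma-p\,u_{\gamma^-},
$$
where $\gamma^-$ is $\gamma$ without its last step. The restriction of $d$ to $E$ is unitriangular. The kernel of $d$ is identified with $\Lambda$ by the equations $u_\gamma=p^{|\gamma|}u$.

Write $\alpha=\alpha_0+p^r\alpha_1$ as in \eqref{almost}. Suppose that a term $p^rc\,u$ occurs in a coordinate of $p^r\alpha_1$ located at a vertex $b$. Choose a path $\gamma$ from $u$ to $b$ with $|\gamma|\le l$, and replace the term by $p^{r-|\gamma|}c\,u_\gamma$. We obtain a short homomorphism
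$$
\alpha':\Lambda\oplus E\to K .
$$
It agrees with $\alpha$ on $\ker d$, and with $\alpha_0$ modulo $p^{e+1}$.

The form $Q=\alpha'^*\psi\alpha'$ is short and vanishes on $\ker d$. It is divisible by $p^{e+1}$, because $\alpha_0^*\psi\alpha_0\equiv0$ modulo $p^r$. Thus
\begin{equation}\label{Q}
Q=\sum c\ u_\gamma\cdot v_{\gamma'},\qquad p^{e+1}\mid c,\qquad |\gamma|,|\gamma'|\le l,
\end{equation}
where in each term the ends of $\gamma$ and $\gamma'$ are a short distance apart.

\smallskip
\emph{Step 2: $Q$ is a short combination of the relations.} Let $I$ be the group of sums $\sum d_{u,\gamma}\cdot\beta_{u,\gamma}$, where $\beta_{u,\gamma}$ is a linear combination of variables located a short distance from the end of $\gamma$. We claim that $Q\in I$. Congruences in this step are modulo $I$.

Let $\omega=(a_0,\dots,a_e)$ be a path from $u$ to $v$, and put
$$
m(\omega,i)=u_{(a_0,\dots,a_i)}\cdot v_{(a_e,\dots,a_i)} .
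$$
Using one relation on each side, we find
$$
m(\omega,i)\equiv p\,u_{(a_0,\dots,a_i)}\cdot v_{(a_e,\dots,a_{i+1})}\equiv m(\omega,i+1).
$$
So the class of $m(\omega,i)$ does not depend on $i$. For $0<i<e$ we also have
$$
m(\omega,i)\equiv p^2\,u_{(a_0,\dots,a_{i-1})}\cdot v_{(a_e,\dots,a_{i+1})},
$$
and the right side does not involve $a_i$. So the class is unchanged by moves. By the choice of $e$, it is the same for all $\omega$ having at most $l_1$ nonconstant steps. Call it $[u,v]$.

Reversing $\omega$ shows that $[u,v]$ has the same symmetry as $u\cdot v$. Hence $u\cdot v\mapsto[u,v]$ defines a homomorphism $\Psi$ from the forms on $\Lambda$ of radius at most $l_1$ to the forms on $\Lambda\oplus E$ modulo $I$.

Consider a term of \eqref{Q}. Extend $\gamma$ by a short path to the end of $\gamma'$, and then by constant steps, until the two lengths add up to $e$. The relations along this extension give
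$$
p^{\,e-|\gamma|-|\gamma'|}\,u_\gamma\cdot v_{\gamma'}\equiv[u,v].
$$
Therefore $Q\equiv\Psi(Q_0)$, where
$$
Q_0=\sum c\,p^{|\gamma|+|\gamma'|-e}\ u\cdot v .
$$
The form $p^eQ_0$ is the restriction of $Q$ to $\ker d$, so it is zero. Also $Q_0=pQ_1$ for some form $Q_1$, and $Q_1$ is killed by $p^{e+1}$. In a direct sum of copies of $\bz$ and $\bz/2$, this forces $pQ_1=0$. Thus $Q_0=0$, and $Q\in I$.

\smallskip
\emph{Step 3: the short datum.} By Step 2 there is a short homomorphism $\beta:\Lambda\oplus E\to E^*$ with $Q+d\cdot\beta=0$. Add the hyperbolic form on $E\oplus E^*$ to $K$. Then
$$
(\alpha',d,\beta):\ \Lambda\oplus E\longrightarrow K\oplus E\oplus E^*
$$
is a short datum.

Modulo $p$, the map $d$ is the projection onto $E$ and $\alpha'$ is $\alpha_0$. In the result we may therefore cancel the two copies of $E$ and the two copies of $E^*$, by a short equivalence mod $p$. What remains is the result of $\alpha$ mod $p$, which has a short contraction.

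Over $\bz[\pi]$, the restriction of $d$ to $E$ is a simple isomorphism. The same cancellation is then a simple equivalence between the new cobordism and the one defined by $\alpha'|_{\ker d}=\alpha$. So the new datum is admissible.
\end{proof}

\subsection{Construction of good data and a proof of Theorem \ref{acyclic}}

By Lemma \ref{realize} and Proposition \ref{shorten}, it is enough to prove the following for each small $\eps$:
\begin{equation}\label{goal}
\text{there is an $l$ such that an $(r,l)$-good datum exists for every $r$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{acyclic} in case \textup{(b)}]
By (F1) there is a short quadratic Poincar\'e complex $(C,\psi_C)$ and a short cobordism from $K(f)$ to $C^{\oplus8}$, both simple contractible over $\bz[\pi]$. Choose a null-homotopy $\chi$ of $\psi_C$ over $\bz[\pi]$. It need not be short, but it does not depend on $r$.

Write $p^r-1$ as a sum of four squares. Multiplication by the corresponding quaternion is a $4\times4$ integer matrix $A$ with $1+A^tA=p^r$. The map
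$$
C^{\oplus4}\to C^{\oplus8},\qquad x\mapsto(x,Ax),
$$
pulls the quadratic structure back to $p^r\psi_C^{\oplus4}$, which has the null-homotopy $p^r\chi^{\oplus4}$. These choices define a null-cobordism of $C^{\oplus8}$ whose matrices have the form \eqref{almost}, with $l$ independent of $r$. It is simple Poincar\'e over $\bz[\pi]$, since every complex involved is simple contractible.

Modulo $p^r$, the graph of $A$ is a Lagrangian of the sum of eight squares. So the cone of the duality map of this null-cobordism has a short contraction modulo $p^r$. Lift it to a short map $h$, and write $\partial h+h\partial=1+p^rZ$. Then $Z$ is a chain map. The cone also has a contraction $h_1$ over $\bz[\pi]$. Both $Z$ and $h_1$ have radius bounded independently of $r$, since only integer coefficients vary with $r$. Now
$$
h-p^rh_1Z
$$
is a contraction of the form \eqref{almost}.

Glue this null-cobordism to the short cobordisms from $K(g)$ to $K(f)$ and from $K(f)$ to $C^{\oplus8}$. Matrices of the form \eqref{almost} are closed under sums, products and adjoints, after enlarging $l$ independently of $r$. So (F3) turns the union into a datum whose matrices have this form, as does a contraction of its result. Reducing mod $p$ gives a short contraction. The datum is admissible because everything attached to the trace from $f$ to $g$ is simple contractible. This proves \eqref{goal}.
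\end{proof}

Case (a) needs two calculations in $L$-theory.

\begin{lemma}\label{coeff}
If $p$ is odd, $\eta(f)$ maps to zero in $H_n(M;\bl(\bz/p^r))$. For $p=2$ it maps to zero if $\kappa(f)=0$. The class $\kappa(f)$ lies in a subgroup isomorphic to $(\bz/2)^{b(M)}$.
\end{lemma}

\begin{proof}
Reduction modulo a nilpotent ideal does not change quadratic $L$-theory \cite{Wall3}, so we may take $r=1$. The homotopy groups of $\bl(\bff_p)$ are finite $2$-groups, so we may localize at $2$. The map $\bl(\bz)\to\bl(\bff_p)$ is a map of modules over symmetric $L$-theory of $\bz$. After localization it is therefore a map of $H\bz_{(2)}$-modules \cite[\S3]{HLN}. Both sides have homotopy only in even degrees. The universal coefficient sequence then shows that the map is determined by its effect on homotopy groups.

In degrees $4i$ the generator is $E_8$, which is hyperbolic modulo every prime. In degrees $4i+2$ the target vanishes for odd $p$, while for $p=2$ the map is the Arf isomorphism. So the map is null for odd $p$. For $p=2$ the image of $H_n(M;\bl(\bz))$ is the sum of the groups $H_j(M;\bff_2)$ with $j\equiv n+2$ mod $4$. The component of $\kappa(f)$ in $H_0$ is the Arf invariant of the surgery obstruction of $f$, which is zero.
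\end{proof}

The same argument applies to the connective spectra, as needed for (F1). Now let $R=\bz/p^r$. Let $J\subset K_1(R[\pi])$ be generated by $K_1(R)$ and $\pi$, and write $L^J$ for the $L$-groups of based complexes with torsion in $J$.

\begin{lemma}\label{oddorder}
If $\pi$ has odd order, then $L_*^h(R)\to L^J_*(R[\pi])$ is an isomorphism.
\end{lemma}

\begin{proof}
A group of odd order has no nontrivial self-dual irreducible representation over $\bar\bff_p$. So $R[\pi]$ modulo its radical is $\bff_p\times B$, where $B$ is a product of matrix algebras over finite fields. On the center of $B$ the involution either exchanges two fields or acts on a field by a nontrivial automorphism.

The group $K_1(B)$ has trivial Tate cohomology, by Hilbert's Theorem 90 and the surjectivity of the norm. So does $K_1(R[\pi])/J$. For odd $p$ this holds because it differs from $K_1(B)$ only by groups of odd order. For $p=2$, the ring $R[\pi]$ is the product of $R$ with matrix algebras over unramified extensions of $R$, and the same two facts about norms apply. The Rothenberg sequence now gives $L^J_*(R[\pi])\cong L^h_*(R[\pi])$. By \cite{Wall3} this is $L^h_*(\bff_p\times B)$.

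A nonsingular form on a free $B$-module is determined by its rank, and that rank can be read off in the factor $\bff_p$. The stable unitary group of $B$ is generated by elementary and hyperbolic matrices. Hence $L^h_*(\bff_p\times B)\cong L^h_*(\bff_p)\cong L^h_*(R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{acyclic} in case \textup{(a)}]
Since $\pi$ is finite, every homomorphism has radius at most the diameter $l$ of the finite complex $\tilde V$. So we need only find, for each $r$, an admissible datum that is short modulo $p^r$ and whose result has a short contraction mod $p$.

By Lemma \ref{coeff} and (F1)--(F3), there is a short datum over $R=\bz/p^r$ whose result has a short contraction, with torsion in $J$. Its union with the trace from $f$ to $g$ defines an element of $L^J_{n+1}(R[\pi])$. By Lemma \ref{oddorder}, we can make this element zero by adding a closed complex over $R$ located at one vertex. The datum remains short. We now lift it to $\bz[\pi]$.

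Suppose that $n$ is odd, and call the datum $(\bar\alpha,\bar\delta)$. After stabilization, its Wall form $\bar w$ is obtained from a hyperbolic form by a change of basis with torsion in $J$. Multiplying one basis element of $\Lambda$ by a unit of $R$ preserves shortness, and so does replacing it by a translate under $\pi$. We may thus assume that the change of basis is a product of elementary matrices. Elementary matrices lift to $\bz[\pi]$. So $\bar w$ lifts to a form $w$ that is obtained from a hyperbolic form by elementary matrices. Choose a short lift $\alpha$ of $\bar\alpha$, and put $\delta=w+\alpha^*s\alpha$. The datum $(\alpha,\delta)$ is admissible and reduces to $(\bar\alpha,\bar\delta)$.

Suppose that $n$ is even. The datum is then a short Lagrangian $\bar\Lambda$ of $K\otimes R$. Let $\Lambda_0\subset K$ be the standard admissible Lagrangian. The formation $(K\otimes R;\Lambda_0\otimes R,\bar\Lambda)$ is zero in $L^J_{n+1}(R[\pi])$. So after stabilization there is a product $\bar u$ of elementary unitary transformations and flips that carries $\Lambda_0\otimes R$ to $\bar\Lambda$, with torsion in $J$ \cite[Chapter 6]{Wall}. Adjust one basis element of $\bar\Lambda$ as before. The two bases of $\bar\Lambda$ then differ by elementary matrices, which we absorb into $\bar u$. Each factor of $\bar u$ lifts to $\bz[\pi]$. The lift carries $\Lambda_0$ to an admissible datum that reduces to $\bar\Lambda$.

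In both parities we have found an $(r,l)$-good datum for every $r$. This proves \eqref{goal}, and completes the proofs of Theorems \ref{acyclic} and \ref{main}.
\end{proof}

\end{document}
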